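\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{subsubsection}
\newtheorem{introthm}[subsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[subsubsection]{Remarks}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\brQ}{\breve{\mathbb{Q}}_p}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\bfI}{\mathbf{I}}
\newcommand{\bfT}{\mathbf{T}}
\newcommand{\rmE}{\mathrm{E}}
\newcommand{\rmF}{\mathrm{F}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
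\newcommand{\calF}{\mathcal{F}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\fkn}{\mathfrak{n}}
\newcommand{\fkc}{\mathfrak{c}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Conj}{\mathrm{Conj}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\pst}{\mathrm{pst}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\hS}{\widehat{S}}
\newcommand{\hB}{\widehat{B}}

\begin{document}

\title[Rationality of Frobenius elements]{Rationality of Frobenius elements attached to points of Shimura varieties}
\author{Claude}
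\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $x$ be a point of a Shimura variety of arbitrary type over a $p$-adic field, and suppose that inertia acts through a finite quotient in one of the associated $\ell$-adic representations, $\ell\neq p$. We show that the representations of the Weil group attached to $x$, for all $\ell$ including $\ell=p$, come from a single homomorphism to the rational points of a reductive group over $\Q$, whose localizations are the centralizers of a power of Frobenius. In particular Frobenius is semisimple, and its conjugacy class is rational and independent of $\ell$. If the group $\bfG$ of the Shimura datum is quasi-split at $p$, Frobenius is adelically conjugate to an element of $\bfG(\Q)$, and $x$ is isogenous to a special point. There is no condition on $p$. Along the way we construct the Rapoport--Zink uniformization map through $x$, without using integral canonical models.
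\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $A$ be an abelian variety over a number field, whose Galois representations take values in its Mumford--Tate group $\bfG$. A place of good reduction, of residue characteristic $p$, determines a Frobenius element in $\bfG(\Q_\ell)$ for each $\ell\neq p$. Kisin and Zhou \cite[Theorem 1.1]{KZ} proved that, if $p>2$, the images of these elements in the variety $\Conj_{\bfG}$ of semisimple conjugacy classes all come from one rational point. Now $A$ is a point of a Shimura variety of Hodge type, and Frobenius elements can be attached to a point of any Shimura variety. In this paper we treat all Shimura varieties and all primes $p$, and we go beyond the comparison of conjugacy classes: we construct the group over $\Q$ which should be the automorphism group of the motive modulo $p$, and we find Frobenius among its rational points.

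Let $(\bfG,X)$ be a Shimura datum. We assume that $Z_{\bfG}(\Q)$ is discrete in $Z_{\bfG}(\A_f)$; this is harmless, since the canonical local systems of a general datum are defined through a quotient $\bfG^c$ with this property. Let $\Sh=\varprojlim_K\Sh_K(\bfG,X)$ be the canonical model, with its right action of $\bfG(\A_f)$. Let $F$ be a finite extension of $\Q_p$ containing the reflex field, with absolute Galois group $\Gamma_F$ and Weil group $W_F$. By an \emph{$F$-point} we mean a pair $(x,\rho)$, where $x\in\Sh(\overline F)$ and $\rho:\Gamma_F\to\bfG(\A_f)$ is a continuous homomorphism such that
\[\sigma(x)=x\cdot\rho(\sigma),\qquad\sigma\in\Gamma_F.\]
Every point of a Shimura variety or stack $\Sh_K(\bfG,X)$ over a number field gives such a pair at each finite place. We write $\rho_\ell$ and $\rho^p$ for the components of $\rho$ in $\bfG(\Q_\ell)$ and $\bfG(\A_f^p)$. We say that $x$ has \emph{potentially good reduction} if the image of inertia under $\rho_\ell$ is finite for some $\ell\neq p$. This is automatic if the Shimura variety is compact; see Remarks \ref{rem:final}.

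For $\ell\neq p$ put $r_\ell=\rho_\ell|_{W_F}$. The representation $\rho_p$ is de Rham \cite{LZ}. The module $D_{\pst}(\rho_p)$ gives an isocrystal with $\bfG$-structure over $\brQ$, whose automorphisms form a reductive group $J$ over $\Q_p$ with $J_{\brQ}\subset\bfG_{\brQ}$. We write $r_p:W_F\to J(\Q_p)$ for the linearized action of the Weil group. Fix a Frobenius lift $\Frob\in W_F$. Our main theorem is the following.

\begin{introthm}\label{introthm:main}
Let $(x,\rho)$ be an $F$-point with potentially good reduction. Then $\rho_p$ is potentially crystalline. There are a connected reductive group $\bfI$ over $\Q$, a homomorphism
\[r:W_F\to\bfI(\Q)\]
with finite image on inertia, and embeddings $\iota_\ell:\bfI_{\Q_\ell}\to\bfG_{\Q_\ell}$ for $\ell\neq p$ and $\iota_p:\bfI_{\Q_p}\to J$, with the following properties.
\begin{enumerate}
\item For every $\ell$, including $\ell=p$, we have $r_\ell=\iota_\ell\circ r$. Every element $r(w)$ is semisimple.
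\item The image of $\iota_\ell$ is the centralizer of $r_\ell(\Frob)^n$, for $n$ sufficiently divisible.
\item After extension of scalars to $\C$, in any manner, the $\iota_\ell$ are all $\bfG(\C)$-conjugate, and hence so are the $r_\ell$. For $w\in W_F$, the image of $r_\ell(w)$ in $\Conj_{\bfG}$ is a $\Q$-point independent of $\ell$.
\item Suppose that $\bfG_{\Q_p}$ is quasi-split. Then each $\rho^p(w)$, $w\in W_F$, is conjugate in $\bfG(\A_f^p)$ to an element of $\bfG(\Q)$ which is elliptic in $\bfG(\R)$. Moreover there is a special point whose representation in $\bfG(\A_f^p)$ agrees with $\rho^p$ on an open subgroup of $\Gamma_F$.
\end{enumerate}
\end{introthm}

The theorem of Kisin and Zhou is the last assertion of (3), for a datum of Hodge type, $p>2$, $\ell\neq p$ and good reduction; see \S\ref{sec:AV}. Part (2) is a form of Tate's theorem on endomorphisms of abelian varieties over finite fields \cite{Tate}. Part (4) is the refinement discussed in \cite[\S6.3]{KZ}, now for an arbitrary Shimura datum.

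For abelian varieties, the work \cite{KZ} was preceded by results of Noot \cite{Noot} and Kisin \cite{Ki}, and it was extended to $p=2$, to $\ell=p$ and to semistable reduction in \cite{KZ2}. In that setting $\bfI$ is a group of self-quasi-isogenies, and Tate's theorem for it is proved in \cite{Ki}, \cite{KMS}. Special points in isogeny classes were constructed in \cite{Ki}, \cite{GLX}, \cite{KZ2} and \cite{ShW}. All of these arguments use abelian varieties. For the remaining Shimura varieties, such as those of type $E_6$ and $E_7$, Klevdal and Patrikis \cite{KP} used superrigidity to compare Frobenius classes outside an unspecified finite set of primes $p$; see also \cite{Pa} and, for $\ell=p$, \cite{HKKP}. For large $p$, Bakker, Shankar and Tsimerman \cite{BST} constructed integral canonical models, and showed that $\mu$-ordinary points lift to special points. This gives the semisimplicity of Frobenius at such points. Theorem \ref{introthm:main} has no restriction on $p$ or on the Newton point.

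We deduce it from a uniformization theorem. Let $\Omega$ be the $p$-adic period domain attached to the isocrystal of $x$, and $\calM\to\Omega$ the local Shimura variety at infinite level \cite{RZ}, \cite{SW}, both over the completion $C$ of $\overline F$. The point $x$ determines a point $m_x\in\calM(C)$.

\begin{introthm}\label{introthm:unif}
Let $(x,\rho)$ be an $F$-point with potentially good reduction. There is a unique $\bfG(\Q_p)$-equivariant morphism $u:\calM\to\Sh_C$ which sends $m_x$ to $x$ and is compatible with the Hodge--Tate period maps and with the connections on the de Rham torsors. It is \'etale at each finite level.
\end{introthm}

The image of $u$, with its Hecke translates, plays the role of the set of points whose reduction is isogenous to that of $x$. The special point in (4) lies in this image.

We now describe the proof. A theorem of Shimizu \cite{Shimizu} gives $u$ on a small ball around $m_x$, and the problem is to continue it analytically. The finiteness argument of Tate, in the form given to it by Kisin \cite{Ki}, can be run with small balls in place of points modulo $p$. It produces a regular element $i\in\bfG(\Q_\ell)$ which moves $x$ very little. We study the locus of all points which are moved very little by $i$. It is open in an algebraic Hecke correspondence, so it has no boundary. On the other hand the displacement can be read off from the periods, so the locus is proper over the period domain. The maximum principle then forces it to be a pro-finite \'etale covering of any given relatively compact part of $\Omega$, once $i$ is replaced by a power.

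It remains to trivialize this covering. Here we borrow from \cite{KZ} the device of replacing $\bfG$ by a Weil restriction from a totally real field. We show that after doing so the period domain, or a retract of it, contains enough complete rational curves. The main input is the theorem of Gleason and Louren\c{c}o \cite{GL} on the connectedness and density of period domains. Finally, $\bfI$ is obtained from the stabilizer of $u$, and Shimura reciprocity at a well chosen special point shows that the Weil group acts through this stabilizer.

The paper is organized as follows. In \S\ref{sec:period} we prove the local results on period domains. In \S\ref{sec:transport} we construct parallel transport on Shimura varieties and carry out Tate's argument. Theorem \ref{introthm:unif} is proved in \S\ref{sec:unif}, and Theorem \ref{introthm:main} in \S\ref{sec:indep}. In \S\ref{sec:AV} we return to abelian varieties and discuss the scope of the results.

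\section{Period domains}\label{sec:period}

\subsection{Modifications of $G$-bundles}

\subsubsection{} Throughout, $C'$ denotes a complete algebraically closed extension of $C$. Analytic spaces are Berkovich spaces over $C$, and smooth spaces and morphisms have no boundary. A non-constant function on a connected smooth space is an open map. We regard analytic spaces, and towers of them, as diamonds \cite{Sch}; topological terms refer to the space of rank one points. A point of a variety over a $p$-adic field is \emph{classical} if it is defined over $\overline\Q_p$. A \emph{polydisc subgroup} of an algebraic group over $C$ is an affinoid subgroup obtained by exponentiating a small lattice in its Lie algebra. These form a basis of neighbourhoods of $1$, and each has a Gauss point over every $C'$.

\subsubsection{}\label{sssec:bundles} Let $G$ be a reductive group over $\Q_p$ and $\{\mu\}$ a conjugacy class of minuscule cocharacters, defined over $E/\Q_p$. Let $\calE_b$ be the $G$-bundle on the Fargues--Fontaine curve attached to $b\in G(\brQ)$, let $\nu$ be its Harder--Narasimhan point, and let $J$ be the $\sigma$-centralizer of $b$. We assume that $\calE_b$ is a modification of type $\mu$ of the trivial bundle at the point $\infty$. Signs are normalized so that this means $\nu\leq\mu^\diamond$ and $\kappa(\calE_b)=\mu^\natural$, where $\mu^\diamond$ is the Galois average of the dominant representative of $\{\mu\}$.

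The slopes of $\ad\,\calE_b$ lie in $[-1,1]$. Let $\fkn\subset\ad\,\calE_b$ be the part of positive slope. We use the following facts from \cite[II.2.5, III.2, III.5]{FS}.
\begin{enumerate}
\item[(a)] $\Aut(\calE_b)=J(\Q_p)\ltimes\exp H^0(\fkn)$. If $\fkn'$ is a direct summand of $\fkn$, then $H^0(\fkn')$ is a perfectoid open polydisc of dimension $\deg\fkn'$, and $H^1(\fkn')$ vanishes over affinoid perfectoid bases.
\item[(b)] In a family of bundles, the locus where the Harder--Narasimhan point is at most a given value is open, and so is the locus where the bundle is trivial. If all geometric fibres are isomorphic to $\calE_b$, the isomorphisms with $\calE_b$ form an $\Aut(\calE_b)$-torsor.
\end{enumerate}

The modifications of $\calE_b$ of type $\mu^{-1}$ are parameterized by a flag variety $\calF$ of its fibre at $\infty$. Let $\Omega\subset\calF$ be the open subset where the modification is trivial, and $\calM\to\Omega$ the $G(\Q_p)$-torsor of trivializations. Thus $\calM$ classifies modifications $\calE_1\dashrightarrow\calE_b$ of type $\mu$. The group $J(\Q_p)$ acts on the left and $G(\Q_p)$ on the right, and there is a Hodge--Tate period map $\calM\to\calF^{\HT}$ to the flag variety of modifications of $\calE_1$. For $K_p\subset G(\Q_p)$ compact open, $\calM_{K_p}=\calM/K_p$ is an \'etale covering space of $\Omega$; see \cite[Lectures 23, 24]{SW}.

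\begin{thm}[\cite{GL}]\label{thm:GL}
For every $C'$, the space $\Omega_{C'}$ is connected and dense in $\calF_{C'}$. \qed
\end{thm}

Twisting by a basic element, we obtain the following variant: if one assumes only that $G$ is adjoint and $\nu\leq\mu^\diamond$, then the locus where the modification is semistable is dense in $\calF_{C'}$.

\subsection{Fixed points of tori}

\subsubsection{}\label{sssec:localRes} For a finite extension $L/\Q_p$, let $G^{(L)}\subset\Res_{L/\Q_p}G_L$ be the preimage of $G^{\ab}\subset\Res_{L/\Q_p}G^{\ab}_L$. We equip it with the images of $b$ and $\{\mu\}$ under the diagonal embedding. Its flag variety is a product of copies of $\calF$, indexed by the embeddings $\tau:L\to C$.

\begin{lemma}\label{lem:fixed}
Suppose that $G$ is quasi-split, and let $T\subset J$ be a maximal torus.
\begin{enumerate}
\item $T$ has a fixed point in $\Omega$.
\item Let $w\in W_E$ have non-zero degree. For a suitable $L$, the maximal torus $T^{(L)}\supset T$ of the $\sigma$-centralizer in $G^{(L)}$ has a fixed point in the period domain of $G^{(L)}$ whose cocharacter in $X_*(T^{(L)})$ is fixed by $w$.
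\end{enumerate}
\end{lemma}
\begin{proof}
We view $T_{\brQ}$ as a maximal torus of $G_{\brQ}$, so that $\nu\in X_*(T)_\Q$. The fixed points of $T$ on $\calF$ correspond to the cocharacters $\mu_T\in X_*(T)\cap\{\mu\}$. If the Galois average of $\mu_T$ is $\nu$, the modification is semistable with $\kappa=0$, hence trivial. For $G$ quasi-split such a $\mu_T$ exists by \cite[Corollary 1.1.17]{KMS}. This gives (1).

For (2), let $L_0\supset E$ be a Galois extension of $\Q_p$ splitting $T$ and $G$. The closure of $\langle w\rangle$ meets the inertia group trivially. Hence, for a large Galois extension $L\supset L_0$, the number of $w$-orbits in $\Gal(L/\Q_p)$ above a given $w$-orbit in $\Gal(L_0/\Q_p)$ is divisible by $[L_0:E]$. Choose representatives $\tau$ of these orbits with a common image in $\Gal(L_0/\Q_p)$. Put $\mu_\tau=\theta_\tau\mu_T$, where $\theta_\tau$ takes each value in $\Gal(L_0/E)$ equally often, and put $\mu_{w^a\tau}=w^a\mu_\tau$. Then $(\mu_\tau)_\tau$ is a $w$-invariant cocharacter of $T^{(L)}$ in the correct class. Its Galois average is the average of the $\tau^{-1}\mu_\tau$, which is the Galois average $\nu$ of $\mu_T$.
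\end{proof}

\subsection{Rational curves}

\subsubsection{}\label{sssec:HN} Suppose that $G$ is quasi-split, and write $\mu^\diamond-\nu=\sum c_\alpha\alpha^\vee$, a sum over simple roots. Let $P$ be the standard parabolic whose Levi subgroup $M$ has as simple roots those $\alpha$ with $c_\alpha>0$ or $\langle\alpha,\nu\rangle=0$. We take $b\in M(\brQ)$, with $\nu$ and $\mu$ dominant. If $c_\alpha=\langle\alpha,\nu\rangle=0$, the dominance of $\mu^\diamond$ gives $\langle\alpha,\mu^\diamond\rangle=0$ and $c_\beta=0$ for the neighbours $\beta$ of $\alpha$. So on each simple factor of $M^{\ad}$, either all $c_\alpha$ are positive, or $\mu$ and $\nu$ are trivial.

Let $\Omega_M\subset\calF_M$ be the period domain and flag variety of $(M,b,\mu)$; they embed in $\Omega\subset\calF$. Let $z$ be a central element of $M(\Q_p)$ which contracts the unipotent radical of $P$. It is central in $J(\Q_p)$ and acts trivially on $\calF_M$. The next lemma is the usual Hodge--Newton decomposition.

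\begin{lemma}\label{lem:HN}
As $n\to\infty$, the maps $z^n:\Omega\to\Omega$ converge, uniformly on compact subsets, to an analytic retraction $\Omega\to\Omega_M$.
\end{lemma}
\begin{proof}
Choose a representation of $G$ over $\Q_p$ in which $P$ is the stabilizer of a line, of highest weight $\chi$. The corresponding line subbundle for $\calE_b$ has degree $\langle\chi,\nu\rangle=\langle\chi,\mu\rangle$. The modification at $m\in\calF$ lowers this degree by at most $\langle\chi,\mu\rangle$, with equality exactly when $m$ lies in the open orbit $P\cdot\calF_M$. If $m\in\Omega$ we must have equality. The line subbundle then has degree $0$ in a trivial bundle, so it is constant. Thus the modification of the $M$-bundle $\calE_b$ at the image of $m$ under the projection $P\cdot\calF_M\to\calF_M$ is trivial. This projection is the limit of the $z^n$.
\end{proof}

\begin{prop}\label{prop:curves}
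Suppose that $G$ is quasi-split, and replace it by $G^{(L)}$, where $L$ splits $G$ and has sufficiently large degree $e$. Then there are a point $o\in\Omega_M(C)$, a dense Zariski open subset $\calF^\circ\subset\calF_M$, and morphisms
\[c_1,\dots,c_e:\bbP^1\times\calF^\circ\to\calF_M\]
with the following properties.
\begin{enumerate}
\item $c_1(0,v)=o$, $c_a(1,v)=c_{a+1}(0,v)$ and $c_e(1,v)=v$.
\item Let $v\in\calF^\circ(C')$, and let $g$ be the Gauss point over $C'$ of a polydisc subgroup of $M^{\ad}$ which is a product over the embeddings of $L$. Then the curves $g\cdot c_a(\bbP^1,v)$ lie entirely in $\Omega_M$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $M_0$ be the Levi subgroup for the original group. Then $M^{\ad}=\Res_{L/\Q_p}M_{0,L}^{\ad}$ and $\calF_M=\calF_{M_0}^e$. Choose any $o\in\Omega_M(C)$ and a product of open cells containing it, and set
\[c_a(s,v)=(v_1,\dots,v_{a-1},(1-s)o_a+sv_a,o_{a+1},\dots,o_e).\]
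These maps extend to $s=\infty$ over a dense open subset $\calF^\circ$, and they satisfy (1).

For (2), it suffices to show that the modified $M^{\ad}$-bundle is semistable. We first modify at the $e-1$ factors other than the $a$-th. Omitting one factor changes $\mu^\diamond$ by $O(1/e)$, so by \S\ref{sssec:HN} the inequality $\nu\leq\mu^\diamond$ persists in $M^{\ad}$ when $e$ is large. The point at which we modify is a translate of a $C'$-point by a Gauss point, and its preimage under a suitable extension of $C'$ contains an open set. By the variant of Theorem \ref{thm:GL}, the resulting bundle $\calE'$ is semistable. Enlarge $C'$ by adjoining the components $g_{a'}$ for $a'\neq a$.

Let $d_0=\dim\calF_{M_0}$, and let $t(\cdot)$ denote the transcendence degree of the residue field of a point over that of $C'$. Let $\zeta=g_aq\in\calF_{M_0,C'}$, where $q$ is any point of the $a$-th component of our curve. The fibres of the map $M_0^{\ad}\times\bbP^1\to\calF_{M_0}$ have dimension $\dim M_0^{\ad}+1-d_0$, and $t(g_a)=\dim M_0^{\ad}$. Hence
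\[t(\zeta)\geq d_0-1.\]
Let $\calE''$ be the modification of $\calE'$ at $\zeta$, with Harder--Narasimhan point $\nu''$, and let $2\rho_M$ be the sum of the positive roots of $M$. We bound $t(\zeta)$ as in \cite[\S4.2]{CS}. By \S\ref{sssec:bundles}(a), the isomorphisms of $\calE''$ with the standard bundle $\calE_{b''}$ in its class contain a perfectoid polydisc of dimension $\langle2\rho_M,\nu''\rangle$. A Gauss point of this polydisc gives a modification $\calE_{b''}\dashrightarrow\calE'$ with $t\geq t(\zeta)+\langle2\rho_M,\nu''\rangle$. Since $\calE'$ is semistable, the space of such modifications is pro-\'etale over a flag variety of dimension $d_0$. It follows that $\langle2\rho_M,\nu''\rangle\leq1$.

By Shapiro's lemma, which preserves this number, we may regard $\calE''$ as a bundle for a split adjoint group over $L$. It has $\kappa=0$. If $\langle\alpha,\nu''\rangle>0$ for a simple root $\alpha$, then the pairing of $\nu''$ with the corresponding fundamental weight is a positive integer, so that $\langle2\rho_M,\nu''\rangle\geq2$. Therefore $\nu''=0$.
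\end{proof}

\section{Parallel transport on Shimura varieties}\label{sec:transport}

\subsection{Preliminaries}

\subsubsection{}\label{sssec:fixed} We return to the datum $(\bfG,X)$, and set $G=\bfG_{\Q_p}$. Fix an isomorphism $C\simeq\C$ over the reflex field. Then $\Sh(C)=\bfG(\Q)\backslash X\times\bfG(\A_f)$. If $y=[h,a]$ is fixed by $g\in\bfG(\A_f)$, then $g=a^{-1}\gamma a$ for an element $\gamma\in\bfG(\Q)$ centralizing $h$. Such a $\gamma$ is semisimple and elliptic in $\bfG(\R)$. If it is regular, $y$ is special.

For a totally real field $\rmF$, let $\bfG'\subset\Res_{\rmF/\Q}\bfG_{\rmF}$ be the preimage of $\bfG^{\ab}$. It underlies a Shimura datum, with the same connected centre, whose Shimura variety $\Sh'$ contains $\Sh$. We call $\bfG'$, or an iterate of this construction, a \emph{Weil restriction} of $\bfG$. The completion of $\rmF$ at one prime may be prescribed. In particular we can arrange that $\bfG'_{\Q_p}=G^{(L)}$ for any $L$, and so that $\bfG'_{\Q_p}$ is quasi-split.

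\subsubsection{}\label{sssec:pHodge} Fix $\ell\neq p$ and a compact open subgroup $K=K_pK_\ell K^{p,\ell}$, where $K_\ell$ is a sufficiently small pro-$\ell$ group; in particular $K$ is neat. Let $S$ be the analytification of $\Sh_K$, and let $\hS\to S$ be the $K_\ell$-torsor $\Sh/K_pK^{p,\ell}$.

By \cite{LZ} and \cite{DLLZ}, the $p$-adic local systems on $S$ are de Rham, and are associated with the standard principal bundle $\calP$. This is a $G$-torsor with a flat connection and a filtration, equivariant for the Hecke action, whose Kodaira--Spencer map is an isomorphism. There is an equivariant Hodge--Tate period map $\Sh\to\calF^{\HT}$. It defines a modification $\calE$ of the trivial $G$-bundle on the relative Fargues--Fontaine curve, which is Hecke equivariant and descends to $S$. The completion of $\calE$ along $\infty$ is $(\calP\otimes\calO\mathbb{B}_{\dR}^+)^{\nabla}$, and its fibre there is $\calP$. See \cite{CS}, \cite[\S2]{PR} and \cite{RC}.

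At a classical point $y$, the bundle $\calE_y$ is obtained functorially from the $(\varphi,N)$-module $D_{\pst}(y)$. It can be identified with the bundle $\calE_b$ of the underlying isocrystal in such a way that automorphisms of $D_{\pst}(y)$ act through $J(\Q_p)$ \cite[Chapter 10]{FF}.

\subsubsection{} Call a classical point of $S$ \emph{good} if inertia has finite image in its $\ell$-adic representation, and let $\calC\subset S$ be the closure of the set of good points. The preimage of $\calC$ in $\Sh$ is stable under $\bfG(\A_f)$. For special points, results similar to the next lemma are proved in \cite{PST}.

\begin{lemma}\label{lem:compact}
$\calC$ is compact.
\end{lemma}
\begin{proof}
By \cite[Theorem 6.5]{dJ}, after a finite extension there is a proper strictly semistable pair $(\mathcal X,D)$ with a proper surjection from the generic fibre of $\mathcal X\setminus D$ to $\Sh_K$. Here $D$ is the horizontal divisor. The pullback of the $K_\ell$-torsor is tame. At a point of the special fibre, let $t_a$ be equations for the branches of $D$ and of the special fibre, and let $N_a$ be the logarithms of the monodromy around them. By Abhyankar's lemma the $N_a$ commute, and the space $R$ of $\Q$-linear relations between them is constant along each of the finitely many strata. If a good point $y$ specializes to such a stratum, then the vector of valuations of the $t_a(y)$ lies in $R$.

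The vertical coordinates of these vectors are bounded. If the horizontal ones were not, $R$ would contain a non-zero vector of non-negative integers supported on the branches of $D$. A germ of a curve in the generic fibre meeting $D$ with these multiplicities would have trivial $\ell$-adic monodromy. Over $\C$ it gives a map from a punctured disc to $\Sh_K(\C)$ which leaves every compact set, and which lifts to $X$, since the fundamental groups of the components of $\Sh_K(\C)$ inject into $K_\ell$. This is impossible, because a holomorphic map from a punctured disc to a bounded symmetric domain extends to the disc.
\end{proof}

\subsection{Transport on small balls}

\subsubsection{}\label{sssec:balls} Let $d$ be the distance function given by a projective embedding of $\Sh_K$ over the reflex field, and fix a continuous metric on the vector bundle attached to $\calP$ and a faithful representation. Let $\calC^+$ be a relatively compact open neighbourhood of $\calC$. By compactness there is $\delta_0>0$ with the following properties. For every $C'$-point $y$ of $\calC^+$ and every $\delta\leq\delta_0$, the ball $B(y,\delta)=\{d(y,\cdot)<\delta\}$ is an open polydisc on which the connection is trivial. The resulting period map from $B(y,\delta)$ to the flag variety of $\calP_y$ is an open immersion, and is bi-Lipschitz with constants independent of $y$. Put
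\[\Delta=\{(y,y'): y\in\calC^+,\ d(y,y')<\delta_0\}\subset S\times S.\]

\begin{prop}\label{prop:transport}
The two pullbacks to $\Delta$ of each of $\hS$, $\calP$ and $\calE$ are canonically isomorphic. These isomorphisms are transitive, and at a classical point $(y,y')$ the last two come from an isomorphism $D_{\pst}(y)\simeq D_{\pst}(y')$ of $(\varphi,N)$-modules. If $(y,y')\in\Delta$ and $y\in\calC$, then $y'\in\calC$.
\end{prop}
\begin{proof}
The first projection of $\Delta$ is locally a fibration in polydiscs, and a polydisc has no non-trivial covering with group an $\ell$-group. This gives the isomorphism for $\hS$. It follows that a classical point of a ball around a good point is good, and the last assertion follows because the projection is open.

For $\calP$ we take the Taylor isomorphism. It is horizontal, so it identifies the completions of the two pullbacks of $\calE$ along $\infty$. The main theorem of \cite{Shimizu} states that a de Rham local system on a polyannulus $\{|T_1|=\dots=|T_n|=1\}$ whose connection is trivial becomes horizontal semistable after a finite extension of the ground field. Any two classical points of a polydisc lie on such a polyannulus inside it. So at classical points of $\Delta$ the Taylor isomorphism respects $\varphi$ and $N$, and extends to the whole curve.

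To extend it everywhere, trivialize both $p$-adic local systems over an affinoid perfectoid pro-finite \'etale cover of an affinoid in $\Delta$. In a representation of $G$, the Taylor isomorphism and its inverse become matrices with entries in $t^{-n}\mathbb B_{\dR}^+$, and we must show that the entries lie in $H^0(\calO(n))$. The obstruction modulo $t^m$ is a section of $H^1(\calO(-m))$, which is a separated sheaf for $m>0$ \cite[II.2.5]{FS}. It vanishes at the classical points, which are dense, so it vanishes.
\end{proof}

We call these isomorphisms \emph{transport}. For $y\in\hS$ above $\calC$ we write $\hB(y,\delta)$ for the lift through $y$ of the ball around its image.

\begin{lemma}\label{lem:equicont}
There is $c\geq1$ such that, for all $y\in\hS$ above $\calC$ and all $g\in\bfG(\Q_\ell)$, the isomorphism $\calP_y\simeq\calP_{yg}$ has norm at most $c$, and $\hB(y,\delta)g\subset\hB(yg,c\delta)$ for $\delta\leq\delta_0/c$.
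\end{lemma}
\begin{proof}
At infinite level at $p$, the torsor $\calP$ is pulled back from $\calF^{\HT}$, and $g$ does not change the Hodge--Tate period. The space of pairs of points above $\calC$ with the same Hodge--Tate period is compact. This gives the first bound. After increasing $c$, the period maps therefore define a map $\hB(y,\delta)\to\hB(yg,c\delta)$. It agrees with translation by $g$ near $y$, since $g$ preserves the filtered connection, and hence everywhere.
\end{proof}

\subsection{Tate's argument}

\subsubsection{}\label{sssec:almost} For points of $\hS$ above $\calC$, write $y\sim y'$ if $y'g\in\hB(yg,\delta_0/c)$ for all $g\in\bfG(\Q_\ell)$. This is a $\bfG(\Q_\ell)$-invariant equivalence relation, and it holds whenever $y'\in\hB(y,\delta_1)$, where $\delta_1=\delta_0/c^2$. We say that $g$ \emph{almost fixes} $y$ if $yg^{-1}\sim y$. Such elements form a group. Composing the Hecke isomorphism $\calE_y\simeq\calE_{yg^{-1}}$ with the transport back to $y$ gives a homomorphism $g\mapsto j(g)$ from this group to $\Aut(\calE_y)$.

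Suppose $y$ is classical. Then $j(g)$ is an automorphism of $D_{\pst}(y)$, so it lies in $J(\Q_p)$. Its action on $\calP_y$ is defined over a finite extension of $\Q_p$, and its powers are bounded by Lemma \ref{lem:equicont}. Hence $j(g)^{n!}\to1$, and, by comparing periods, $yg^{-n!}\to y$. It follows that if we shrink $K^{p,\ell}$, or pass to a Weil restriction, then a power of $g$ still almost fixes $y$.

\begin{prop}\label{prop:Tate}
Let $(x,\rho)$ be a good $F$-point, and assume that $\rho(\Gamma_F)$ normalizes $K$. Let $Z\subset\bfG_{\Q_\ell}$ be the centralizer of $\rho_\ell(\Gamma_F)$.
\begin{enumerate}
\item The Zariski closure of $\rho_\ell(\Gamma_F)$ is reductive. In particular each $\rho_\ell(w)$ is semisimple.
\item The elements of $Z(\Q_\ell)$ which almost fix $x$ form a cocompact lattice $\Lambda_\ell$. For $g\in\Lambda_\ell$, the automorphism $j(g)$ commutes with $\Gamma_F$.
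\end{enumerate}
\end{prop}
\begin{proof}
For $F'/F$ finite, the set $\calC(F')$ is compact, so it is covered by finitely many balls of any given radius.

If (1) fails, choose a cocharacter $\lambda$ over $\Q_\ell$ whose parabolic contains the Zariski closure, and which contracts its unipotent radical. Then the conjugates $\lambda(\ell)^{-n}\rho_\ell\lambda(\ell)^n$ converge to a representation whose Zariski closure has smaller dimension. For $F'$ large they all map $\Gamma_{F'}$ into $K_\ell$, and they are the representations attached to the points $x\lambda(\ell)^n\in\calC(F')$. By Proposition \ref{prop:transport} their restrictions to $\Gamma_{F'}$ fall into finitely many $K_\ell$-conjugacy classes. So the limit is conjugate to $\rho_\ell$ on $\Gamma_{F'}$, a contradiction. Since the identity component of the Zariski closure is commutative, it is a torus.

For (2), an element of $K_\ell$ which almost fixes $x$ is trivial, so $\Lambda_\ell$ is discrete. Choose $F'$ with $\rho(\Gamma_{F'})\subset K$. The points $xg$, $g\in Z(\Q_\ell)$, map to $\calC(F')$, and they are fixed by the semilinear automorphisms $y\mapsto\sigma(y)\rho(\sigma)^{-1}$ of $\hS$. Choose $\delta\leq\delta_1$ so that these automorphisms carry $\delta$-balls into $\delta_0$-balls. Suppose that $xg_1$ and $xg_2$ map to the same $\delta$-ball, so that $xg_1\in\hB(xg_2k,\delta)$ with $k\in K_\ell$. Applying these automorphisms, we find that $xg_2k$ and $xg_2\rho_\ell(\sigma)k\rho_\ell(\sigma)^{-1}$ lie on the same lifted ball. Hence $k\in Z(\Q_\ell)$, and $g_2kg_1^{-1}\in\Lambda_\ell$. Thus $\Lambda_\ell\backslash Z(\Q_\ell)/(K_\ell\cap Z(\Q_\ell))$ is finite. The last assertion holds because transport and the Hecke action commute with the Galois action.
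\end{proof}

Call a semisimple element \emph{very regular} if the centralizer of each of its non-zero powers is a maximal torus. On $\Q_\ell$-points this is a Zariski open condition, since extensions of $\Q_\ell$ of bounded degree contain only finitely many roots of unity. We use the Borel density theorem in the following form: the Zariski closure of a lattice in the $\Q_\ell$-points of a reductive group contains every split torus \cite[II.4]{Margulis}.

\begin{cor}\label{cor:regular}
Let $(x,\rho)$ be a good $F$-point and let $w\in W_F$ have non-zero degree. After replacing $F$ by a finite extension fixed by $w$, and $\bfG$ by a Weil restriction, $\Lambda_\ell$ contains a very regular element.
\end{cor}
\begin{proof}
The closure of $\langle\rho_\ell(w)\rangle$ is open in $\rho_\ell(\Gamma_F)$, so we may assume that they are equal. Then $Z$ contains a maximal torus $T$. Take a Weil restriction from a field $\rmF$ such that $\rmF\otimes\Q_\ell$ splits $T$. The new group $Z$ contains a split torus with very regular elements, and we conclude by Borel density.
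\end{proof}

\section{Uniformization}\label{sec:unif}

In this section $(x,\rho)$ is a good $F$-point. We apply the notation of \S\ref{sssec:bundles} to $\calE_b=\calE_x$, so that $\calF$ is the flag variety of $\calP_x$. A \emph{frame} at a point $y$ of $S$ is an isomorphism $\calE_y\simeq\calE_x$. A framed point determines a point of $\calM_{K_p}$, whose image in $\Omega$ is its \emph{period}.

\subsection{Leaves}

\begin{definition}
Let $Y\subset\Omega$ be connected and open, and let $K^p$ be a closed subgroup of $K_\ell K^{p,\ell}$. A \emph{leaf} over $Y$ of level $K^p$ is a $G(\Q_p)$-equivariant morphism $u:\calM|_Y\to\Sh/K^p$, commuting with the Hodge--Tate period maps, such that the resulting trivialization of $u^*\calP$ is horizontal. A \emph{leaf through $x$} is a leaf over $\Omega$ of level $\{1\}$ with $u(m_x)=x$.
\end{definition}

The identity $\sigma(x)=x\rho(\sigma)$ gives a semilinear action of $\Gamma_F$ on $\calE_x$, and hence on $\calM$.

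\begin{lemma}\label{lem:leaves}
\begin{enumerate}
\item A leaf is \'etale at each finite level. Two leaves which agree at a $C$-point are equal.
\item A leaf through $x$ satisfies $\sigma(u(m))=u(\sigma m)\rho^p(\sigma)$ for $\sigma\in\Gamma_F$, and its image lies above $\calC$.
\item If there is a leaf through $x$ for a Weil restriction $\bfG'$, then it restricts to a leaf through $x$ for $\bfG$.
\end{enumerate}
\end{lemma}
\begin{proof}
At finite level and near a $C$-point $m$, a leaf is the inverse of the period map on a ball around $u(m)$. As $Y$ is connected, every connected component of $\calM_{K_p}|_Y$ meets the image of $m\,G(\Q_p)$. So (1) follows from the identity principle. The formula in (2) follows from (1). It shows that the points above classical points of $\Omega$, which are dense, map to good points.

For (3), choose for each $K$ a level $K'\supset K$ such that $\Sh_K\to\Sh'_{K'}$ is a closed immersion \cite[1.15]{De}. Near the image of $m_xG(\Q_p)$, the map $\calM_{K_p}\to\Sh'_{K'}$ factors through $\Sh_K$, by the functoriality of period maps. By Theorem \ref{thm:GL} and the identity principle, it does so everywhere. Now pass to the limit over $K$.
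\end{proof}

\subsection{The locus almost fixed by a Hecke operator}

\subsubsection{}\label{sssec:Z} Let $\calC_\infty$ be the preimage of $\calC$ in $\Sh/K^{p,\ell}$, and put
\[f:\calZ=(\calC_\infty\times_{\calF^{\HT}}\calM)/G(\Q_p)\longrightarrow\Omega.\]
This map is proper, by Lemma \ref{lem:compact}. Its base change to $\calM_{K_p}$ classifies framed points of $\hS$ above $\calC$. A section of $f$ over $Y$ is the same as an equivariant map $\calM|_Y\to\calC_\infty$ commuting with the Hodge--Tate period maps. An element $(j,g)\in J(\Q_p)\times\bfG(\Q_\ell)$ acts on $\calZ$ by $(y,m)\mapsto(yg^{-1},jm)$.

Let $V\subset\Omega$ be a relatively compact open subset, and $\widetilde V\subset\calM_{K_p}$ a relatively compact open subset with image $V$. By properness, the frames above $\widetilde V$ and their inverses are bounded. So by \S\ref{sssec:balls} a framed point above $\widetilde V$ can be transported, within a small ball, to a unique framed point with any prescribed period sufficiently near its own, uniformly in the point. Two points of $\widetilde V$ with the same image differ by one of finitely many Hecke correspondences at $p$, which preserve the connection. Hence this operation descends to $\calZ|_V$. Thus, for a small polydisc subgroup $\bbD\subset\Aut(\calP_x)$, and after replacing $V$ by $\bbD V$, we obtain an action of $\bbD$ on $\calZ|_V$: the point $g*\zeta$ is the transport of $\zeta$ to the period $gf(\zeta)$. Transport commutes with the action of $J(\Q_p)\times\bfG(\Q_\ell)$.

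\subsubsection{}\label{sssec:W} For $g\in\bfG(\A_f)$, let $\calW_g$ be the open subset of the analytification of $\Sh_{K\cap g^{-1}Kg}$ defined by $y\in\calC^+$ and $d(y,yg^{-1})<\delta_1$. It is smooth. As in \S\ref{sssec:almost}, the bundle $\calE$ on $\calW_g$ carries an automorphism $j_y$. This is horizontal on $\calP$, so its geometric conjugacy class is locally constant.

Now let $i\in\bfG(\Q_\ell)$ be very regular, with centralizer $T$. The points $y\in\hS$ above $\calC^+$ with $yi^{-1}\in\hB(y,\delta_1)$ form a $(T(\Q_\ell)\cap K_\ell)$-torsor over a union $\calW_i^\circ$ of connected components of $\calW_i$. The $\ell$-adic monodromy on $\calW_i^\circ$ lies in a torus. By Grothendieck's monodromy theorem its classical points are good, so $\calW_i^\circ$ lies above $\calC$.

\subsubsection{}\label{sssec:Y} Suppose that $i$ is very regular and almost fixes $x$, and put $j=j(i)$. Replacing $i$ by a power, we assume that $j=\exp\xi$ with $\xi\in\Lie\,J$ small. Let $J_\xi$ and $\fkn^\xi$ be the centralizers of $\xi$ in $J$ and $\fkn$, and let $U=\exp H^0(\fkn^\xi)$. We say that the pair $(x,i)$ is
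\begin{itemize}
\item \emph{rigid} if $\fkn^\xi=0$;
\item \emph{minimal} if there are no $n\geq1$ and classical point $y\in\calW^\circ_{i^n}$ such that $j_y$ is geometrically conjugate to $j^n$ and the Harder--Narasimhan point of $\calE_y$ is strictly smaller than $\nu$.
\end{itemize}
Both properties pass to powers of $i$, and rigidity is preserved by Weil restriction. If $j$ is very regular, the pair is rigid.

Given $V$ and $\bbD$ as in \S\ref{sssec:Z}, and $n$ so divisible that $j^n$ lies deep inside $\bbD$, set
\[\calY_n=\{\zeta\in\calZ|_V:(j,i)^n\zeta=j^n*\zeta\}.\]
This is closed in $\calZ|_V$, hence proper over $V$. It is stable under transport, and it contains $(x,m_x)$ if $V$ contains the period of $x$. For $n\mid n'$ we have $\calY_n\subset\calY_{n'}$.

The pullback $\widetilde\calY_n$ of $\calY_n$ to $\widetilde V$ consists of the framed points $y$ of $\hS$ above $\widetilde V$ for which $yi^{-n}\in\hB(y,\delta_1)$ and the frame carries $j_y$ to $j^n$. Indeed, this follows from the injectivity of the period map on balls.

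\begin{lemma}\label{lem:chart}
Suppose that $(x,i)$ is rigid or minimal. Then $\widetilde\calY_n$ is open in a torsor under
\[(J_\xi(\Q_p)\ltimes U)\times(T(\Q_\ell)\cap K_\ell)\]
over an open subset of $\calW_{i^n}^\circ$. Each point of the base has a connected affinoid neighbourhood $W$ such that the torsor is trivial on the universal pro-finite \'etale cover $W_\infty$ of $W$.
\end{lemma}
\begin{proof}
We work on the components of $\calW^\circ_{i^n}$ where $j_y$ is conjugate to $j^n$. There $\xi_y=n^{-1}\log j_y$ and its semisimple part are sections of $\ad\,\calE$, given in a faithful representation by fixed polynomials in $j_y$. Let $y_0$ be a point which admits a frame carrying $\xi_{y_0}$ to $\xi$. We must find such a frame over $W_\infty$, for a neighbourhood $W$ of $y_0$.

First, $\calE_y\simeq\calE_x$ for $y$ near $y_0$. In the minimal case this follows from \S\ref{sssec:bundles}(b), since a non-empty open set has classical points. In the rigid case, the semisimple part $\xi_s$ also has $\fkn^{\xi_s}=0$, so its centralizer in $\ad\,\calE_x$ has slope $0$. The isomorphisms $\calE_y\simeq\calE_x$ respecting semisimple parts then form a torsor on the curve under the connected reductive group $J_{\xi_s}$. This torsor is trivial at $y_0$, and hence near $y_0$.

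For $W$ small, $W_\infty$ is affinoid perfectoid, and by \S\ref{sssec:bundles} there is a frame over it. It carries $\xi_y$ to $\xi_0+\xi_+$, with $\xi_0\in\Lie\,J$ constant and $\xi_+\in H^0(\fkn)$. By the hypothesis on $y_0$ we may assume $\xi_0=\xi$. Choose a sub-isocrystal $\fkc$ of the adjoint isocrystal complementary to the image of $\ad\,\xi$. By induction on slopes, we can alter the frame by a section of $\exp H^0(\fkn)$ so that $\xi_+\in H^0(\fkc\cap\fkn)$.

Now $\xi_y$ is horizontal, so over $B_{\dR}$ it is geometrically conjugate to $\xi$ at every point. The slice $\xi+\fkc$ is transverse to the conjugacy class of $\xi$ at $\xi$, so $\xi$ is an isolated point of their intersection. The slope cocharacter preserves this intersection and contracts $\xi+\xi_+$ to $\xi$. Hence $\xi_+=0$.
\end{proof}

\begin{prop}\label{prop:minimal}
A minimal pair is rigid.
\end{prop}
\begin{proof}
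Choose $\widetilde V$ containing the image $m$ of $m_x$, and let $\calK$ be the fibre of $\widetilde\calY_n$ over $m$. It is compact. The frame and the Kodaira--Spencer isomorphism trivialize the canonical bundle $\omega$ of $S$ on $\calK$, so a section of a power of $\omega$ gives a function $s$ on $\calK$. We claim that $s$ takes only values of type 1 in the Berkovich affine line.

The radius of a point of the affine line is upper semicontinuous. If the claim fails, let $\eta\in\calK$ be a point where the radius of $s(\eta)$ takes its maximum $R>0$. By Lemma \ref{lem:chart}, there is an open subset $N\subset W_\infty\times U$, lying over the interior of $W$, with a map to $\widetilde\calY_n$ whose image contains $\eta$. After shrinking $N$ we can transport to the period of $m$, and we get a map $N\to\calK$ sending some point $\eta'$ to $\eta$. Near $\eta'$, the pullback of $s$ is within $R/2$ of a function $s'$ defined at a finite level of the tower $W_\infty\times U$. This finite level is a smooth space, and $s'$ is not locally constant since $s'(\eta')=s(\eta)$. So $s'$ is open, and takes values of radius greater than $R$ near $\eta'$. The same then holds for $s$, which is a contradiction.

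It follows that $s$ is constant on connected subsets of $\calK$. Since the sections of a power of $\omega$ embed $S$, a connected subset of $\calK$ maps to a single point of $S$. Now take $g$ in a small connected neighbourhood of $1$ in $U$. Alter the tautological frame of $x$ by $g$, and transport back to the period of $m$. This gives a connected subset of $\calK$, which must map to $x$. So $g$ fixes the period of $x$. It then induces an automorphism of the trivial bundle, that is, an element of $G(\Q_p)$. By connectedness $g=1$, and hence $U=\{1\}$.
\end{proof}

\begin{prop}\label{prop:covering}
If $(x,i)$ is rigid, then $\calY_n\to V$ is pro-finite \'etale.
\end{prop}
\begin{proof}
Let $H$ be a small compact open subgroup of $J_\xi(\Q_p)\times T(\Q_\ell)$. Besides its given action on $\calY_n$, it has a \emph{vertical} action over $V$, in which $h=(h_p,h_\ell)$ acts by $\zeta\mapsto h_p^{-1}*(h\zeta)$. We show that, for $H$ small enough, this action is free and the quotient $\overline\calY$ is finite \'etale over $V$.

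Call a point $\eta$ \emph{thick} if $\eta=g*\eta_0$, where $g$ is the Gauss point of $\bbD$ over the field of $\eta_0$. Fix a polydisc subgroup $\bbD'$ in the interior of $\bbD$, and take $H$ with $H_p\subset\bbD'$, where $H_p$ is its image in $J(\Q_p)$. A thick point is stable under $\bbD'$, so it has a basis of $\bbD'$-stable neighbourhoods. Let $N\subset\widetilde\calY_n$ be such a neighbourhood of a lift of $\eta$, stable under $H$. By Lemma \ref{lem:chart}, the given action of $H$ is free, and the quotient $N/H$ is a smooth analytic space.

By the Ax--Sen--Tate theorem, the coordinates of $f$ at $\eta$ are limits of values of functions on the spaces $N/H$. So after shrinking $N$ and $H$ there is an analytic map $f':N/H\to\calF$ which is as close to $f$ as we like, compared with the size of $\bbD'$. Let $\psi(\zeta)$ be the transport of $\zeta\in N$ to the period $f'(\zeta)$. The map $f$ identifies each $\bbD'$-orbit of a $C'$-point with a polydisc, and on this polydisc $\psi$ is an analytic map close to the identity, hence an automorphism. Therefore $\psi$ is an automorphism of $N$, and $f'$ has invertible differential, so it is \'etale. By construction $f\circ\psi=f'$, and $\psi$ carries the given action of $H$ to the vertical one. So near $\eta$ the vertical action is free, and $\overline\calY\to V$ is \'etale. The set of thick points is compact, so one $H$ works for all of them.

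The pullbacks of $\calY_n$ along the action and the projection $\bbD\times V\to V$ are isomorphic by transport. By what we have shown, and by properness, the pullback of $\overline\calY$ is finite \'etale, and the action is free, over a neighbourhood of the set of fibrewise Gauss points of $\bbD\times V$. This neighbourhood is a $v$-cover of $V$, and we conclude by descent \cite{Sch}.
\end{proof}

\begin{prop}\label{prop:rigidleaf}
If $(x,i)$ is rigid, then there is a leaf through $x$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:leaves}(3) and \S\ref{sssec:almost}, we may assume that $G$ is quasi-split and satisfies the conclusion of Proposition \ref{prop:curves}. We claim that $\calY_n$ is constant over every connected compact analytic domain $A\subset\Omega$ over which it is defined. A closed subcovering of a constant covering of $A$ is constant, so in proving this we are free to enlarge $V$ and $n$.

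First let $A$ be a connected compact analytic domain in $\Omega_M\cap\calF^\circ$. Let $\bbD_M\subset M^{\ad}$ be a polydisc subgroup, as in Proposition \ref{prop:curves}, so small that transport by it is defined over $A\cup\{o\}$. Let $\Sigma\subset\bbD_M\times A$ be the set of fibrewise Gauss points; it is homeomorphic to $A$. For $(g,v)\in\Sigma$, the curves $g\,c_a(\bbP^1,v)$ lie in $\Omega_M$, and they sweep out a compact set. Enlarging $V$ and $n$, we may assume that these curves lie in $V$ for all $(g,v)$ in a neighbourhood $O$ of $\Sigma$.

Every finite \'etale covering of $\bbP^1\times O$ comes from $O$. So the pullbacks of $\calY_n$ to $O$ along $(g,v)\mapsto gv$ and $(g,v)\mapsto go$ are isomorphic. By transport, the first is the pullback of $\calY_n|_A$ along the projection, and the second is constant. Let $A'$ be a connected component of a finite \'etale quotient of $\calY_n|_A$. It splits over $O$, while the preimage of $\Sigma$ in $\bbD_M\times A'$ is homeomorphic to $A'$ and so is connected. Hence $A'=A$, and $\calY_n|_A$ is constant.

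Next let $A$ be any connected compact analytic domain in $\Omega_M$. The space $A\cap\calF^\circ$ is connected, and is exhausted by domains of the previous kind. So the covering is constant over it, and hence over $A$ by normality.

Finally let $A\subset\Omega$. The element $z$ of \S\ref{sssec:HN} commutes with $j$, so for $n$ sufficiently divisible it identifies $\calY_n|_A$ with $\calY_n|_{z^kA}$. For $k$ large, Lemma \ref{lem:HN} and transport identify the latter with a pullback from a connected compact subset of $\Omega_M$. This proves the claim.

As $\Omega$ is connected, the sections through $(x,m_x)$ glue to a section of $\calZ$ over $\Omega$. Near each $C$-point it agrees with transport, because both are sections of the covering $\calY_n$. So it is a leaf of level $K^{p,\ell}$. By \S\ref{sssec:almost} this applies to every $K^{p,\ell}$, and by Lemma \ref{lem:leaves}(1) we may pass to the limit.
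\end{proof}

\subsection{Automorphisms of a leaf}

\subsubsection{}\label{sssec:Lambda} Suppose that there is a leaf $u$ through $x$. Put
\[\Lambda=\{(j,g^p)\in J(\Q_p)\times\bfG(\A_f^p):u(jm)=u(m)(g^p)^{-1}\text{ for all }m\}.\]
By Lemma \ref{lem:leaves}(1), it suffices to check this condition at a single $C$-point $m$. If $g\in\bfG(\Q_\ell)$ almost fixes $x$, then the pair $(j(g),g)$ satisfies it at $m_x$ at level $K^{p,\ell}$, because $u$ extends the inverse of the period map on the ball around $x$. Hence $(j(g),gk)\in\Lambda$ for some $k\in K^{p,\ell}$.

\begin{prop}\label{prop:rational}
Suppose that $G$ is quasi-split, and let $(j,g^p)\in\Lambda$. Then $j$ is semisimple, and there are $m\in\calM(C)$ and $g_p\in G(\Q_p)$ with $jm=mg_p$. For any such $m$, the point $u(m)$ is fixed by $(g_p,g^p)$. In particular $g^p$ is conjugate in $\bfG(\A_f^p)$ to an elliptic element $\gamma\in\bfG(\Q)$, and $j$ is geometrically conjugate to $\gamma$.
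\end{prop}
\begin{proof}
Let $j_s$ be the semisimple part of $j$. By Lemma \ref{lem:fixed}(1) we have $j_sm=mg_p$ for some $m$ and $g_p$. Put $g=(g_p,g^p)$. Choose $\lambda_n\in J(\Q_p)$ such that $j_n=\lambda_n^{-1}j\lambda_n$ tends to $j_s$, and put $y_n=u(\lambda_nm)$. Then
\[y_ng^{-1}=u(\lambda_nm_n),\qquad m_n=j_nj_s^{-1}m.\]
The maps $u\circ\lambda_n$ are leaves with image above $\calC$. So they are given by transport on a neighbourhood of $m$ in $\calM_{K_p}$ which does not depend on $n$. It follows that $d(y_n,y_ng^{-1})\to0$. Thus $y_n\in\calW_g$ for large $n$, and $j_{y_n}$ is conjugate to $j_n$, hence to $j$.

By Lemma \ref{lem:compact} the $y_n$ have an accumulation point, which lies on the Zariski closed locus $y=yg^{-1}$ of $\calW_g$. Its connected component in $\calW_g$ contains some $y_n$, and also a $C$-point $y$ of this locus. A lift of $y$ to $\Sh$ is fixed by an element of $Kg$. Away from $\infty$, the automorphism $j_y$ is the $p$-component of this element, which is semisimple by \S\ref{sssec:fixed}. Since the class of $j_y$ is locally constant, $j$ is semisimple.

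If $jm=mg_p$, then $u(m)g_p=u(m)(g^p)^{-1}$, and the modification $m$ conjugates $g_p$ to $j$. The remaining assertions follow from \S\ref{sssec:fixed}.
\end{proof}

\begin{cor}\label{cor:jregular}
Let $x$ be any good classical point, and let $i$ be a very regular element which almost fixes $x$. Then $j(i)$ is very regular.
\end{cor}
\begin{proof}
We may replace $i$ by a power. There are only finitely many possible Harder--Narasimhan points. So we may replace $(x,i)$ by a minimal pair $(y,i^n)$ for which $j_y$ is geometrically conjugate to $j(i)^n$. This pair is rigid by Proposition \ref{prop:minimal}. Pass to a Weil restriction which is quasi-split at $p$. By Proposition \ref{prop:rigidleaf} there is a leaf through $y$. By \S\ref{sssec:Lambda} and Proposition \ref{prop:rational}, suitable powers of $j(i)$ and $i$ are geometrically conjugate to the same rational element.
\end{proof}

\begin{proof}[Proof of Theorem \ref{introthm:unif}]
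Choose $\ell$ for which $x$ is good. By Corollary \ref{cor:regular} and Lemma \ref{lem:leaves}(3), we may assume that a very regular element $i$ almost fixes $x$. The pair $(x,i)$ is rigid by Corollary \ref{cor:jregular}. Now apply Proposition \ref{prop:rigidleaf} and Lemma \ref{lem:leaves}(1).
\end{proof}

\section{Independence of $\ell$ for Shimura varieties}\label{sec:indep}

Let $(x,\rho)$ have potentially good reduction. Let $u$ be the leaf through $x$, and $\Lambda$ the group of \S\ref{sssec:Lambda}. For $\lambda\in\Lambda$ we write $\lambda_p\in J(\Q_p)$ and $\lambda_\ell\in\bfG(\Q_\ell)$, $\ell\neq p$, for its components. If $\Lambda'$ is the corresponding group for a Weil restriction, then Lemma \ref{lem:leaves} gives
\[\Lambda=\Lambda'\cap(J(\Q_p)\times\bfG(\A_f^p)).\]

\subsection{The action of the Weil group}

\begin{lemma}\label{lem:classes}
The components of an element $\lambda\in\Lambda$ are semisimple, and their images in $\Conj_{\bfG}$ are equal to one and the same $\Q$-point. In particular, each projection $\lambda\mapsto\lambda_\ell$ is injective.
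\end{lemma}
\begin{proof}
Apply Proposition \ref{prop:rational} in a Weil restriction from a field $\rmF$. We get a semisimple $\gamma\in\bfG(\rmF)$ such that, for every class function $\phi\in\Q[\bfG]^{\bfG}$ and every $\ell$, we have $\phi(\gamma)\otimes1=1\otimes\phi(\lambda_\ell)$. This forces $\phi(\gamma)\in\Q$.
\end{proof}

\begin{prop}\label{prop:Weil}
The representation $\rho_p$ is potentially crystalline, and for each $w\in W_F$ the element $r(w)=(r_p(w),\rho^p(w))$ lies in $\Lambda$.
\end{prop}
\begin{proof}
Elements of non-zero degree generate $W_F$, so we assume that $w$ has non-zero degree. We may replace $\bfG$ by a Weil restriction, and $F$ by a finite extension fixed by $w$. So we may assume that $G$ is quasi-split. By Corollaries \ref{cor:regular} and \ref{cor:jregular}, we may also assume that there is an element $(j,g^p)\in\Lambda$ such that $j$ is a very regular automorphism of $D_{\pst}(x)$ commuting with $\Gamma_F$. The monodromy operator commutes with $j$, so it vanishes.

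Let $T\subset J$ be the centralizer of $j$. It contains $r_p(W_F)$, so $T$ commutes with the Galois action on $D_{\pst}(x)$, and $T_F$ acts on $\calP_x$. Hence $\Gamma_F$ permutes the fixed points of $T$ on $\calF$ according to its action on $X_*(T)$. By Lemma \ref{lem:fixed}(2), after a further replacement of $\bfG$ and $F$, there is a point $m\in\calM(C)$ whose period is $F$-rational and fixed by $T$. Write $jm=mg_p$ and $\sigma m=m\rho'_p(\sigma)$, and put $y=u(m)=[h,a]$. By Lemma \ref{lem:leaves}(2),
\[\sigma(y)=y\cdot(\rho'_p(\sigma),\rho^p(\sigma)),\qquad\sigma\in\Gamma_F.\]
The representation $\rho'_p$ commutes with $g_p$, and it differs from $\rho_p$ only in the filtration on $D_{\pst}$.

By Proposition \ref{prop:rational}, $(g_p,g^p)=a^{-1}\gamma_0a$ for a very regular $\gamma_0\in\bfG(\Q)$. Its centralizer $\bfT$ is a torus through which $h$ factors. We embed $\bfT(\A_f)$ in $\bfG(\A_f)$ by conjugation by $a^{-1}$, so that $\rho'_p$ takes values in $\bfT(\Q_p)$. Up to sign, $\mu_h$ is the Hodge--Tate cocharacter of $\rho'_p$, so it is defined over $F$. Let $s_\sigma\in F^\times$ correspond to $\sigma\in W_F$ under local class field theory, normalized as in the definition of canonical models. The reciprocity law for $(\bfT,h)$ gives
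\[\sigma(y)=y\cdot t(\sigma),\qquad t(\sigma)=N_{F/\Q_p}(\mu_h(s_\sigma))\in\bfT(\Q_p).\]
Thus $(\rho'_p(\sigma)t(\sigma)^{-1},\rho^p(\sigma))$ fixes $y$. By \S\ref{sssec:fixed} it is a rational element $\gamma(\sigma)$, which lies in $\bfT(\Q)$ because its $p$-component lies in $\bfT(\Q_p)$.

The factorization $\rho'_p=\gamma\cdot t$ is the decomposition of a locally algebraic character into its smooth and algebraic parts. So the linearized action of $W_F$ on $D_{\pst}(\rho'_p)=D_{\pst}(\rho_p)$ is induced by $\gamma$; see \cite[Appendix B]{Conrad}. In other words $r_p(w)m=m\gamma(w)_p$. Therefore
\[u(r_p(w)m)=y\,\gamma(w)_p=y\,\rho^p(w)^{-1},\]
and $r(w)\in\Lambda$ by \S\ref{sssec:Lambda}.
\end{proof}

Since $r_p$ has finite image on inertia, so does $r$, by Lemma \ref{lem:classes}. In particular $x$ is good for every $\ell\neq p$.

\subsection{The group $\bfI$}

\begin{proof}[Proof of Theorem \ref{introthm:main}]
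Put $\pi=r(\Frob)$, and let $\Lambda^0\subset\Lambda$ be the subgroup of elements which commute with some positive power of $\pi$. It contains $r(W_F)$. Let $Z_\ell$ be the centralizer of $\pi_\ell^n$ in $\bfG_{\Q_\ell}$, or in $J$ if $\ell=p$, for $n$ sufficiently divisible. It is the centralizer of a torus, so it is connected and reductive. The slopes of the isocrystal are given by the valuations of the eigenvalues of $\pi_p$, so $Z_{p,\brQ}$ is also the centralizer of $\pi_p^n$ in $\bfG_{\brQ}$. By Lemma \ref{lem:classes}, the dimension of $Z_\ell$ is therefore independent of $\ell$.

We claim that $\Lambda^0$ is Zariski dense in every $Z_\ell$. Fix a faithful representation $V$ of $\bfG$. Choose $\ell_0\neq p$ such that $\bfG$ and the characteristic polynomial of $\pi$ on $V$ split over $\Q_{\ell_0}$. Then $Z_{\ell_0}$ is split. By Proposition \ref{prop:Tate}, applied over a large extension of $F$, and by \S\ref{sssec:Lambda}, the image of $\Lambda^0$ in $Z_{\ell_0}(\Q_{\ell_0})$ contains a lattice. By Borel density it is Zariski dense. For any other $\ell$, Lemma \ref{lem:classes} shows that the representations of $\Lambda^0$ on $V$ at $\ell$ and at $\ell_0$ have the same rational character. Over $\C$ they thus have isomorphic semisimplifications. So the Zariski closure of $\Lambda^0$ in $Z_\ell$ has dimension at least $\dim Z_{\ell_0}=\dim Z_\ell$. This proves the claim.

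Let $R$ be the quotient of $\Q[\Lambda^0]$ by the radical of the trace form of this character. Since $Z_\ell$ is reductive, the span of $\Lambda^0$ in $\mathrm{End}(V\otimes\Q_\ell)$ is semisimple, and its trace form is non-degenerate. So this span is $R\otimes\Q_\ell$; for $\ell=p$ the same holds over $\brQ$. Let $\bfI$ be the Zariski closure of $\Lambda^0$ in the group of units of $R$. We obtain isomorphisms $\iota_\ell:\bfI_{\Q_\ell}\simeq Z_\ell$ with $\iota_\ell(\lambda)=\lambda_\ell$. For $\ell=p$ the isomorphism is at first defined over $\brQ$, and it descends because it takes a Zariski dense set of $\Q_p$-points to $\Q_p$-points. With Proposition \ref{prop:Weil} and Lemma \ref{lem:classes}, this proves (1), (2) and the last assertion of (3).

Let $\iota,\iota':\bfI_\C\to\bfG_\C$ be obtained from two of the $\iota_\ell$ by extension of scalars. They induce the same map to $\Conj_{\bfG}$, since they do so on $\Lambda^0$. So after conjugation we may assume that they agree on a maximal torus of $\bfI_\C$. This torus contains the central element $\pi^n$, so by (2) they have the same image. An automorphism of a connected reductive group which is trivial on a maximal torus is inner. This proves (3).

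The first assertion of (4) follows from Propositions \ref{prop:rational} and \ref{prop:Weil}. For the second, take a very regular element $i$ of the lattice in $Z_{\ell_0}(\Q_{\ell_0})$ used above. Proposition \ref{prop:rational} gives a special point $u(m)$, where the period of $m$ is fixed by $j(i)$. As $j(i)$ is regular and is defined over a finite extension of $F$, this period is classical. We conclude by Lemma \ref{lem:leaves}(2).
\end{proof}

\section{Frobenius elements for abelian varieties}\label{sec:AV}

\subsection{Mumford--Tate groups}

\subsubsection{} Let $A$ be an abelian variety over a number field $\rmE\subset\C$, with Mumford--Tate group $\bfG$ and Hodge structure $h$. Assume that the Galois action on the Tate modules is given by a homomorphism $\rho:\Gal(\overline\rmE/\rmE)\to\bfG(\A_f)$. The conjugacy class $X$ of $h$ gives a Shimura datum of Hodge type, which satisfies our condition on the centre, and whose reflex field is contained in $\rmE$; compare \cite[\S6]{KZ}. The tower $\Sh$ embeds in a Siegel tower, and the moduli description of the latter shows that $x=[h,1]$ satisfies $\sigma(x)=x\rho(\sigma)$. Applying Theorem \ref{introthm:main} over $\rmE_v$, we obtain the following statement, which contains \cite[Theorem 1.1]{KZ}.

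\begin{cor}
Let $p$ be any prime, and let $v\mid p$ be a place of $\rmE$ at which $A$ has potentially good reduction. For every element $w$ of the Weil group at $v$ there is $\gamma\in\Conj_{\bfG}(\Q)$ which is the class of $r_\ell(w)$ for all $\ell$, including $\ell=p$. If $\bfG_{\Q_p}$ is quasi-split, then $\gamma$ is the class of an elliptic element of $\bfG(\Q)$ which is conjugate to $\rho_\ell(w)$ in $\bfG(\Q_\ell)$ for every $\ell\neq p$. \qed
\end{cor}

\subsection{Complements}

\begin{remarks}\label{rem:final}
\leavevmode
\begin{enumerate}
\item Suppose that $\Sh_K(\bfG,X)$ is proper. Then \S\ref{sssec:balls}, Proposition \ref{prop:transport} and the proof of the first assertion of Proposition \ref{prop:Tate}(1) apply with $S$ in place of $\calC$, and to every $F$-point. Since a non-zero monodromy operator generates a normal unipotent subgroup of the Zariski closure of $\rho_\ell(\Gamma_F)$, every point has potentially good reduction. Thus for a point of a compact Shimura variety over a number field, Theorem \ref{introthm:main} holds at every finite place.
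\item For a non-compact Shimura variety we prove nothing about points with non-zero monodromy operator. For abelian varieties with semistable reduction, independence of $\ell$ at such points is proved in \cite{KZ2}.
\item We have not shown that $\Lambda^0$ is all of $\bfI(\Q)$, as Theorem \ref{introthm:main} does not require it.
\end{enumerate}
\end{remarks}

\begin{thebibliography}{HKKP}

\bibitem[BST]{BST} B. Bakker, A. N. Shankar and J. Tsimerman, \emph{Integral canonical models of exceptional Shimura varieties}, arXiv:2405.12392.

\bibitem[CS]{CS} A. Caraiani and P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. \textbf{186} (2017).

\bibitem[Co]{Conrad} B. Conrad, \emph{Lifting global representations with local properties}, preprint (2011).

\bibitem[dJ]{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996).

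\bibitem[De]{De} P. Deligne, \emph{Travaux de Shimura}, S\'eminaire Bourbaki, Exp. 389, Lecture Notes in Math. \textbf{244}, Springer, 1971.

\bibitem[DLLZ]{DLLZ} H. Diao, K.-W. Lan, R. Liu and X. Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. \textbf{36} (2023).

\bibitem[FF]{FF} L. Fargues and J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque \textbf{406} (2018).

\bibitem[FS]{FS} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[GL]{GL} I. Gleason and J. Louren\c{c}o, \emph{On the connectedness of $p$-adic period domains}, arXiv:2210.08625.

\bibitem[GLX]{GLX} I. Gleason, D. G. Lim and Y. Xu, \emph{The connected components of affine Deligne--Lusztig varieties}, arXiv:2208.07195.

\bibitem[HKKP]{HKKP} J. Huryn, K. S. Kedlaya, C. Klevdal and S. Patrikis, \emph{Compatibility of $F$-isocrystals on adjoint Shimura varieties}, arXiv:2505.04492.

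\bibitem[Ki]{Ki} M. Kisin, \emph{Mod $p$ points on Shimura varieties of abelian type}, J. Amer. Math. Soc. \textbf{30} (2017).

\bibitem[KMS]{KMS} M. Kisin, K. Madapusi Pera and S. W. Shin, \emph{Honda--Tate theory for Shimura varieties}, Duke Math. J. \textbf{171} (2022).

\bibitem[KZ1]{KZ} M. Kisin and R. Zhou, \emph{Independence of $\ell$ for Frobenius conjugacy classes attached to abelian varieties}, arXiv:2103.09945.

\bibitem[KZ2]{KZ2} M. Kisin and R. Zhou, \emph{Strongly compatible systems associated to semistable abelian varieties}, arXiv:2505.02165.

\bibitem[KP]{KP} C. Klevdal and S. Patrikis, \emph{Compatibility of canonical $\ell$-adic local systems on adjoint Shimura varieties}, arXiv:2303.03863.

\bibitem[LZ]{LZ} R. Liu and X. Zhu, \emph{Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. \textbf{207} (2017).

\bibitem[Ma]{Margulis} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

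\bibitem[No]{Noot} R. Noot, \emph{Classe de conjugaison du Frobenius d'une vari\'et\'e ab\'elienne sur un corps de nombres}, J. London Math. Soc. \textbf{79} (2009).

\bibitem[PR]{PR} G. Pappas and M. Rapoport, \emph{$p$-adic shtukas and Shimura varieties}, Camb. J. Math. \textbf{12} (2024).

\bibitem[Pa]{Pa} S. Patrikis, \emph{Compatibility of canonical $\ell$-adic local systems on Shimura varieties, II}, arXiv:2504.00305.

\bibitem[PST]{PST} J. Pila, A. N. Shankar and J. Tsimerman, \emph{Canonical heights on Shimura varieties and the Andr\'e--Oort conjecture}, with an appendix by H. Esnault and M. Groechenig, arXiv:2109.08788.

\bibitem[RZ]{RZ} M. Rapoport and Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies \textbf{141}, Princeton Univ. Press, 1996.

\bibitem[RC]{RC} J. E. Rodr\'iguez Camargo, \emph{Locally analytic completed cohomology}, arXiv:2209.01057.

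\bibitem[Sc]{Sch} P. Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem[SW]{SW} P. Scholze and J. Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Studies \textbf{207}, Princeton Univ. Press, 2020.

\bibitem[ShW]{ShW} X. Shen and P. Wu, \emph{On $p$-adic uniformization of Shimura varieties}, arXiv:2611.40550.

\bibitem[Sh]{Shimizu} K. Shimizu, \emph{A $p$-adic monodromy theorem for de Rham local systems}, Compos. Math. \textbf{158} (2022).

\bibitem[Ta]{Tate} J. Tate, \emph{Endomorphisms of abelian varieties over finite fields}, Invent. Math. \textbf{2} (1966).

\end{thebibliography}

\end{document}
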